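\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tpsi}{\widetilde\psi}

\title[Period growth of the first Grigorchuk group]{Exact period growth of the first Grigorchuk group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the largest order of an element of length at most $n$ in the first Grigorchuk group lies between two constant multiples of $n^\theta$. Here $\theta=\log 8/\log\rho=1.1722\ldots$ and $\rho$ is the real root of $8X^3-45X^2-12X-4$.
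\end{abstract}

\maketitle

\section{Introduction}

The first Grigorchuk group $\Gamma$ was introduced in \cite{Gri80} as an answer to the general Burnside problem: it is finitely generated and infinite, and the order of each of its elements is a power of $2$. It later became the first example of a group of intermediate growth \cite{Gri84}. Its volume growth exponent $0.7674\ldots$ was found by Bartholdi \cite{Bar98} (upper bound) and Erschler and Zheng \cite{EZ} (lower bound). Its conjugacy problem is solvable in polynomial time \cite{LMU}, and even in linear time \cite{MSU}. See \cite{Harpe,Gri05} for surveys. The orders of elements of $\Gamma$ are unbounded, and this paper is about the following quantitative form of that fact, which goes back to \cite{Gri83}.

\medskip\noindent
\textbf{Period growth problem for $\Gamma$.}
Find, up to constant factors, the function
$$
\pi(n)=\max\{\ord(g)\mid g\in\Gamma,\ |g|\le n\},
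$$
where $|g|$ is the word length in the standard generators.

\medskip
We solve this problem. Let $\rho=5.89389\ldots$ be the real root of the polynomial $8X^3-45X^2-12X-4$. We prove that, for some $c_0>0$ and all $n\ge1$,
$$
c_0\,n^\theta\le\pi(n)\le 165\,n^\theta,
\qquad\mbox{where }\ \theta=\frac{\log 8}{\log\rho}=1.1722\ldots.
$$
In particular, the period growth of $\Gamma$ is superlinear.

Grigorchuk showed that $\pi$ is bounded by a polynomial. Bartholdi and \v Suni\'c \cite{BS} proved that $\pi(n)=O(n^{3/2})$, and they found other groups of the same family whose period growth is at least linear. The best earlier lower bound for $\Gamma$ that we know of has order $n^{1/2}$; see \cite{BS,BGS} for background. As far as we know, even the existence of $\lim\log\pi(n)/\log n$ was open. More recent work on period growth concerns groups in which it is very slow \cite{Pet}, its relation to lawlessness \cite{Bra21}, and Thompson and Houghton groups \cite{BBIP}.

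Our starting point is the method of Modi, Seedhom and Ushakov \cite{MSU}. They attach a \emph{splitting tree} to an element, control the tree by a weighted norm that decreases along its edges, and carry information from children to parents by means of cosets of the branching subgroup $K$. The same tree records the order of the element; this recursion is classical and is also behind the bound in \cite{BS}. The norm in \cite{MSU} is the one of \cite{Bar98} and is the same at all vertices. To get a sharp upper bound we let the weights depend on the $K$-coset of the vertex. This singles out one periodic pattern of five splittings, along which the order drops by the factor $8$ and the norm by the factor $\rho$.

For the lower bound we climb the tree along that pattern. Lifting one word at a time, as in \cite[Section 4]{MSU}, loses a constant factor at each step, which changes the exponent. Instead we cut a word into many pieces, write the pieces as values of a single word with switches, and lift all of them at once. Several ingredients come from elsewhere. The substitutions $\sigma$ and $\zeta$ are due to Lysenok \cite{Lys} and to Bartholdi and Erschler \cite{BE}; the action of $\zeta$ on the tree is exploited in \cite{EZ}. The switches use the standard double commutator argument for branch groups, in the spirit of Barrington \cite{Barr}, and coordinatewise commutator computations in $\Gamma$ appear in \cite{Bra17}. Finally, we need a version of the fact that long words of a substitution are close in edit distance. Best and Peres \cite{BP} proved this for primitive substitutions with the rate that we use. Our substitution is not primitive and our alignments must respect cosets, so we give a full proof.

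Section \ref{se:prelim} fixes notation and defines the norms. Section \ref{se:upper} contains the upper bound (Theorem \ref{th:upper}) and Section \ref{se:lower} the lower bound (Theorem \ref{th:lower}).

\section{Preliminaries: the Grigorchuk group $\Gamma$}
\label{se:prelim}

\subsection{The group $\Gamma$}

Groups act on the right, $g^h=h^{-1}gh$ and $[g,h]=g^{-1}h^{-1}gh$. An element of a wreath product $\Gamma\wr\Sym(Y)$ is written as $(g_y)_{y\in Y}\,p$. We call the $g_y$ its \emph{entries} and $p$ its \emph{permutation}. Let $\tau$ be the transposition of $\{0,1\}$, so that $\tau(g_0,g_1)=(g_1,g_0)\tau$.

The group $\Gamma=\langle a,b,c,d\rangle$ acts on the binary tree $\{0,1\}^\ast$. It is defined by the embedding $\psi:\Gamma\to\Gamma\wr\Sym(\{0,1\})$ with
$$
\psi(a)=\tau,\qquad \psi(b)=(a,c),\qquad \psi(c)=(a,d),\qquad \psi(d)=(1,b).
$$
The generators are involutions, and $\{1,b,c,d\}$ is a Klein four-group. An element $g$ is \emph{even} if $\psi(g)$ has trivial permutation, and \emph{odd} otherwise. The even elements form the subgroup $\St(1)$. On it we write $\psi(g)=(\phi_0(g),\phi_1(g))$; both $\phi_0$ and $\phi_1$ map $\St(1)$ onto $\Gamma$.

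Let $x=abab$, so that $\psi(x)=(ca,ac)$, and let $K$ be the normal closure of $x$. We use the following standard facts, see \cite[Chapter VIII]{Harpe}.
\begin{itemize}
\item $\Gamma$ is a $2$-group and $\Gamma/[\Gamma,\Gamma]\cong(\mathbb Z/2)^3$.
\item $\Gamma/K$ is the direct product of the dihedral group of order $8$ generated by the images of $a$ and $d$, and the group of order $2$ generated by the image of $b$.
\item $K\times K\le\psi(K)$.
\end{itemize}
The image of $g$ in $\Gamma/[\Gamma,\Gamma]$ is called the \emph{type} of $g$. Note that $K\le[\Gamma,\Gamma]$.

We call $ab$, $ac$, $ad$ the \emph{syllables}. Their types form a basis of $\Gamma/[\Gamma,\Gamma]$. Since $a=ab\,(ac)^{-1}ad$ and $\Gamma$ is periodic, every element of $\Gamma$ is a product of syllables.

\subsection{Splitting tree}

If $\psi(g)=(g_0,g_1)$, then the \emph{children} of $g$ are $g_0$ and $g_1$. If $\psi(g)=(g_0,g_1)\tau$, then $g$ has the single child $g_0g_1$. Iterating gives the splitting tree of \cite{MSU}, except that we label vertices by group elements and do not stop at short labels. Conjugate elements have the same children up to conjugacy. For odd $g$ we have $\psi(g^2)=(g_0g_1,g_1g_0)$. Hence
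\begin{equation}\label{eq:order}
\ord(g)=
\begin{cases}
\max(\ord(g_0),\ord(g_1)) & \mbox{if $g$ is even},\\
2\ord(g_0g_1) & \mbox{if $g$ is odd}.
\end{cases}
\end{equation}

The children of a product of syllables $g=az_1\cdots az_n$ are easy to read off. If $n$ is even, then each child is a product of the letters $\phi_0(z_i)$ for $i$ of one parity and the letters $\phi_1(z_i)$ for $i$ of the other parity. If $n$ is odd, then the child is a product of all $2n$ letters $\phi_0(z_i)$, $\phi_1(z_i)$ in some order. (Here $\phi_0(d)$ is the empty word.)

\subsection{Norms}

An element is \emph{small} if it is conjugate to one of $1,a,b,c,d$. Small elements have order at most $2$, and their children are small. By cyclic permutations and the relations of $\langle a\rangle$ and $\{1,b,c,d\}$, every word in $a,b,c,d$ can be \emph{cyclically reduced} to a word of length at most $1$ or to a product of syllables.

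A \emph{weight vector} is a triple $\gamma=(\gamma_b,\gamma_c,\gamma_d)$ of positive numbers satisfying the triangle inequalities. It gives the weight $\gamma_z$ to the syllable $az$. Put $\|g\|_\gamma=0$ if $g$ is small. Otherwise let $\|g\|_\gamma$ be the least total weight of a product of syllables conjugate to $g$. For $\one=(1,1,1)$ we have $\|g\|_\one\le|g|/2$. Define
\begin{align*}
E\gamma&=(\gamma_d+m,\ \gamma_b+m,\ \gamma_c+m),\quad\mbox{where } m=\min(\gamma_b,\gamma_c),\\
O\gamma&=\left(\tfrac12(\gamma_b+\gamma_c+\gamma_d),\ \gamma_b,\ \gamma_c\right).
\end{align*}
The maps $E$ and $O$ are homogeneous, and $E$, $O$ and $\|g\|_\gamma$ are monotone in $\gamma$ for the coordinatewise order.

\begin{lemma}\label{le:norm}
If $\gamma$ is a weight vector, then so are $E\gamma$ and $O\gamma$. Let $h$ be a child of $g$. Then $\|h\|_{E\gamma}\le\|g\|_\gamma$ if $g$ is even, and $\|h\|_{O\gamma}\le\|g\|_\gamma$ if $g$ is odd.
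\end{lemma}

\begin{proof}
We assign weights $\delta_a,\delta_b,\delta_c,\delta_d$ to single letters. In the even case put
$$
\delta_a=m,\qquad \delta_b=\gamma_d,\qquad \delta_c=\gamma_b,\qquad \delta_d=\gamma_c.
$$
Then each of $\phi_0(z)$, $\phi_1(z)$ weighs at most $\gamma_z$. In the odd case put
$$
\delta_a=\frac{\gamma_b+\gamma_c-\gamma_d}{2},\quad
\delta_b=\gamma_d,\quad
\delta_c=\frac{\gamma_b-\gamma_c+\gamma_d}{2},\quad
\delta_d=\frac{-\gamma_b+\gamma_c+\gamma_d}{2}.
$$
Then $\phi_0(z)$ and $\phi_1(z)$ together weigh exactly $\gamma_z$. In both cases the weights are non-negative and $\delta_b,\delta_c,\delta_d$ satisfy the triangle inequalities. The triple $(\delta_a+\delta_b,\delta_a+\delta_c,\delta_a+\delta_d)$ equals $E\gamma$ in the first case and $O\gamma$ in the second, so these are weight vectors.

We may assume that $g$ is not small and is a product of syllables of weight $\|g\|_\gamma$. Then $h$ is given by a word of $\delta$-weight at most $\|g\|_\gamma$. Cyclic reduction does not increase the $\delta$-weight, and the inequalities follow.
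\end{proof}

Since $E\one=2\cdot\one$ and $O\one\ge\one$, the norm $\|\cdot\|_\one$ never increases from a parent to a child, and it is at least halved when the parent is even.

\section{Upper bound on the period growth}
\label{se:upper}

\subsection{Cosets along a path}

\begin{lemma}\label{le:types}
The following holds.
\begin{itemize}
\item[(a)] If $g$ has type $ab$, $ac$, $ad$ or $a$, then its child has type $ac$, $ad$, $b$ or $1$ respectively. In the last two cases the child lies in $bK$ and in $K$ respectively.
\item[(b)] The children of an element of $K$ have type $1$ or $ac$. The children of an element of $bK$ have type $a$ or $c$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By the description of children, the type of the child of an odd element $g$ is the image of the type of $g$ under the linear map $ab\mapsto ac$, $ac\mapsto ad$, $ad\mapsto b$. The type $a$ is the product of the three basis elements, so it goes to $1$.

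It remains to show that an even child of an odd element lies in the normal subgroup $B=K\cup bK$. The quotient $\Gamma/B$ is dihedral and is generated by $a$ and $d$. Let $f\mapsto\bar f$ be its automorphism that exchanges $a$ and $d$. The entries of $\psi(g)$ satisfy $g_1=\bar g_0$ in $\Gamma/B$, because this holds for the generators and is preserved by products. So the child of an odd element has the form $f\bar f$ in $\Gamma/B$. If $f$ is a word of even length in $a,d$, then $f\bar f=1$. If the length is odd, then $f\bar f$ contains an odd number of letters $a$, and the child is odd.

(b) Both entries of any conjugate of $x$ have type $ac$, and $\psi(b)=(a,c)$.
\end{proof}

A \emph{run} in a descending path of a splitting tree is a maximal sequence of consecutive odd vertices. Lemma \ref{le:types} has the following consequences.
\begin{itemize}
\item[(R1)] A run has length at most $3$. The vertex that follows it lies in $K\cup bK$, and it lies in $bK$ if the length is at least $2$.
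\item[(R2)] A run that starts at a child of an element of $K$ has length $2$.
\item[(R3)] A run that starts at a child of an element of $bK$ has length $1$, and the vertex that follows it lies in $K$.
\end{itemize}

\subsection{Choice of weights}

Put
$$
\mu=8\rho=47.151\ldots,\qquad \kappa=\rho^{1/3}=1.8063\ldots.
$$
Then $\mu$ is the real root of $X^3-45X^2-96X-256$, and $\kappa^\theta=2$.

On vectors with $\gamma_c\le\gamma_b$ the map $E$ is linear. If this linear formula is used for both occurrences of $E$, then the composition $OOEOE$ has the matrix
$$
\frac18\begin{pmatrix}9&34&19\\6&28&18\\8&16&8\end{pmatrix}.
$$
The integer matrix here has characteristic polynomial $X^3-45X^2-96X-256$. So $\rho$ is an eigenvalue of the composition, with eigenvector $\bv=(v_b,v_c,1)$, where $v_c=\frac{3(\rho+2)}{4(\rho-2)}$ and $v_b=\rho-1-2v_c$. Put $\bu=\kappa^{-1}OE\bv$. Numerically,
\begin{gather*}
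(1.85,\,1.52,\,1)\le\bv\le(1.86,\,1.53,\,1),\\
(2.47,\,1.39,\,1.86)\le\bu\le(2.48,\,1.40,\,1.87).
\end{gather*}
Both are weight vectors, and in both the second coordinate is less than the first. So the linear formula does apply, and
\begin{equation}\label{eq:tight}
OE\bv=\kappa\bu,\qquad OOE\bu=\kappa^2\bv.
\end{equation}

\begin{lemma}\label{le:slack}
The weight vector $\bff=(5.5,\,5,\,5.5)$ satisfies
\begin{gather*}
EE\bu\ge\bff,\qquad EE\bv\ge\bff,\qquad E\bff\ge\bff,\\
O\bff\ge\kappa\bu,\qquad O^i\bff\ge\kappa^i\bv\quad(i=1,2,3).
\end{gather*}
\end{lemma}

\begin{proof}
The lower bounds on $\bu$ and $\bv$ give
$$
EE\bu\ge(6.03,\,6.5,\,7.11),\qquad EE\bv\ge(5.56,\,5.04,\,5.89),
$$
and $E\bff=(10.5,\,10.5,\,10)$. The remaining inequalities follow from
\begin{align*}
O\bff&=(8,\,5.5,\,5), & \kappa\bu&\le(4.5,\,2.6,\,3.4),\\
&&\kappa\bv&\le(3.4,\,2.8,\,1.9),\\
O^2\bff&=(9.25,\,8,\,5.5), & \kappa^2\bv&\le(6.1,\,5.1,\,3.3),\\
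O^3\bff&=(11.375,\,9.25,\,8), & \kappa^3\bv&\le(11,\,9.1,\,5.9).
\qedhere
\end{align*}
\end{proof}

\subsection{The bound}

\begin{theorem}\label{th:upper}
$\ord(g)\le165\,|g|^\theta$ for every non-trivial $g\in\Gamma$.
\end{theorem}

\begin{proof}
Let $\ord(g)=2^k$. We may assume that $k\ge8$. Descend the splitting tree of $g$, always passing to a child of largest order, and consider the part of this path on which the order exceeds $2$. None of its vertices is small. It is finite, because an odd vertex halves the order and an even vertex at least halves $\|\cdot\|_\one$. By \eqref{eq:order} it contains exactly $k-1$ odd vertices.

Mark every vertex of this part that immediately follows a run. By (R1), a marked vertex $h$ lies in $K\cup bK$. Put $N(h)=\|h\|_\bu$ if $h\in K$, and $N(h)=\|h\|_\bv$ if $h\in bK$.

Let $h,h'$ be consecutive marked vertices. The path from $h$ to $h'$ passes through $e\ge1$ even vertices, including $h$, and then through a run of some length $i$. We claim that
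\begin{equation}\label{eq:drop}
N(h)\ge\kappa^i N(h').
\end{equation}
Suppose that $e=1$. By (R1)--(R3), either $h\in K$, $i=2$ and $h'\in bK$, or $h\in bK$, $i=1$ and $h'\in K$. In both cases \eqref{eq:drop} follows from Lemma \ref{le:norm} and \eqref{eq:tight}.

Suppose that $e\ge2$. By Lemma \ref{le:norm} and the first line of Lemma \ref{le:slack}, the first vertex of the run has $\bff$-norm at most $N(h)$. Hence $\|h'\|_{O^i\bff}\le N(h)$. Now \eqref{eq:drop} follows from (R1) and the second line of Lemma \ref{le:slack}.

At most three odd vertices precede the first marked vertex $h_1$, and at most three follow the last marked vertex $h_2$. Also $N(h_2)\ge1$. Therefore
$$
\kappa^{k-7}\le N(h_1)\le2.48\,\|h_1\|_\one\le2.48\,\|g\|_\one\le1.24\,|g|.
$$
Raising this to the power $\theta$ gives $2^k\le128\,(1.24\,|g|)^\theta\le165\,|g|^\theta$.
\end{proof}

\section{Lower bound on the period growth}
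\label{se:lower}

By \eqref{eq:tight}, the cheapest paths repeat the pattern odd, odd, even, odd, even. In this section we build short elements that follow this pattern. The letter $C$ denotes an absolute positive constant, whose value may change from one occurrence to the next.

\subsection{Five splittings at once}

Define the homomorphism $\tpsi(g)=(a,1)\,\psi(g)\,(a,1)$. Thus $\tpsi(g)=(ag_0a,g_1)$ if $\psi(g)=(g_0,g_1)$, and $\tpsi(g)=(ag_0,g_1a)\tau$ if $\psi(g)=(g_0,g_1)\tau$. Since $K$ is normal, $K\times K\le\tpsi(K)$.

Let $\Phi$ and $\Phi'$ be homomorphisms from subgroups of $\Gamma$ to $\Gamma\wr\Sym(Y_1)$ and $\Gamma\wr\Sym(Y_2)$. Applying $\Phi$, and then applying $\Phi'$ to every entry, gives a homomorphism to $\Gamma\wr\Sym(Y_1\times Y_2)$. It is defined on the subgroup of those $g$ for which all entries of $\Phi(g)$ lie in the domain of $\Phi'$. Let $\Pi$ be obtained in this way by applying, in turn,
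$$
\tpsi,\quad\tpsi,\quad\phi_1,\quad\tpsi,\quad\phi_1.
$$
It takes values in $\Gamma\wr\Sym(Y)$, where $Y=(\mathbb Z/2)^3$. Let $\Pi_j$ be its $j$th iterate, with values in $\Gamma\wr\Sym(Y^j)$. A statement about $\Pi_j(g)$ includes the claim that $\Pi_j(g)$ is defined.

An element of $\Gamma\wr\Sym(Y^j)$ is a \emph{cycle with label $h$} if its permutation is a single cycle of length $8^j$, one entry is $h$, and the other entries are trivial.

\begin{lemma}\label{le:t}
There is $t\in acK$ such that $\Pi(t)$ is a cycle with label $ac$.
\end{lemma}

\begin{proof}
Direct computation gives
\begin{gather*}
\phi_1(ada\,x)=ac,\qquad \tpsi(acaca)=(ada,ada)\tau,\qquad \phi_1(aca\,x^2)=cac,\\
\tpsi(acaba)=(ada,aca)\tau,\qquad \tpsi(ac)=(ad,1)\tau.
\end{gather*}
Modulo $K$ we have $cac\equiv acaca$ and $acaba\equiv ad$. An entry of $\psi(g)$ or $\tpsi(g)$ can be changed freely within its $K$-coset without changing $gK$. Starting from $g_4=ada\,x$, we can therefore choose in turn
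\begin{align*}
g_3&\in acacaK &&\mbox{with }\tpsi(g_3)=(ada,g_4)\tau,\\
g_2&\in acaK &&\mbox{with }\phi_1(g_2)=g_3,\\
g_1&\in adK &&\mbox{with }\tpsi(g_1)=(ada,g_2)\tau,\\
t&\in acK &&\mbox{with }\tpsi(t)=(g_1,1)\tau.
\end{align*}
Now compute $\Pi(t)$. Each application of $\tpsi$ meets exactly one non-trivial entry. That entry is odd, so the length of the cycle doubles. Each entry $ada$ is sent to $1$ by the following $\phi_1$. The last remaining entry is $\phi_1(g_4)=ac$.
\end{proof}

For a vertex $v$ of the binary tree and $g\in K$, let $\iota_v(g)\in K$ be the element that acts as $g$ on the subtree below $v$ and trivially elsewhere.

\begin{lemma}\label{le:switch}
For every $y\in Y$ there is a product $x_y$ of four conjugates of $x$ such that $\Pi(x_y)$ has trivial permutation, entry $x$ at $y$, and trivial entries elsewhere.
\end{lemma}

\begin{proof}
We have $\phi_1(\iota_{1v}(x))=\iota_v(x)$ and $\tpsi(\iota_{1v}(x))=(1,\iota_v(x))$. For non-empty $v$ we also have $\tpsi(\iota_{0v}(x))=(\iota_{v'}(x),1)$, where $v'$ is $v$ with the first letter changed. So we can take $x_y=\iota_v(x)$ for a suitable $v$ of length $5$.

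Note that $x^{-1}=x^a$, that $\iota_1(g)=\iota_0(g)^a$, and that $\phi_0$ is onto. By induction on the length of $v$, all the elements $\iota_v(x^{\pm1})$ with $v$ of a given length are conjugate. It therefore suffices to write $\iota_{00000}(x^{-1})$ as a product of four conjugates of $x^{\pm1}$.

We have $\psi([ca,x])=(bad,ca)(ca,ac)=(x^{-1},1)$, whence $[x,\iota_0(x)]=\iota_{00}(x^{-1})$; this identity is also used in \cite{Bra17}. So for $g=\iota_{000}(x)$ and $h=\iota_{0000}(x)$ we get $[g,h]=\iota_{00000}(x^{-1})$. Since $x$ moves the vertex $000$, the element $g^x$ commutes with $g$ and $h$. Hence
$$
[g,h]=[g\,(g^{-1})^x,\,h]=[[g^{-1},x],\,h],
$$
which is a product of four conjugates of $x^{\pm1}$.
\end{proof}

\subsection{Schemes}

A \emph{scheme} is a word over the four symbols $ab$, $ac$, $ad$, $\ast$. A \emph{value} of a scheme $S$ is an element of $\Gamma$ obtained by replacing each $\ast$, independently, with $1$ or $x$. Denote the set of values by $[S]$. All values lie in one coset of $K$, called the \emph{coset} of $S$. If this coset is $K$, then $S$ is a \emph{$K$-scheme}. Looking at types, we see that a $K$-scheme contains each syllable an even number of times.

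For $w\in\Gamma$ let $\langle w\rangle_\ast$ be a scheme of the form $w'\ast w''$, where $w'$ and $w''$ are products of syllables representing $w^{-1}$ and $w$. Its values are $1$ and $x^w$.

Consider the substitutions
\begin{align*}
\zeta:\quad& ab\mapsto ab\,ad\,ac, && ac\mapsto ab\,ab, && ad\mapsto ac\,ac,\\
\sigma:\quad& ab\mapsto ac\,ad, && ac\mapsto ac\,ab, && ad\mapsto ac\,ac.
\end{align*}
For each syllable $s$ one checks that $\sigma(s)$ is even with $\phi_1(\sigma(s))=s$. One also checks that $\tpsi(\zeta(s))$ equals $(s,s)\tau$ for $s=ab$ and $(s,s)$ otherwise. Put $Z(s)=\zeta(\zeta(\sigma(\zeta(\sigma(s)))))$. Then
\begin{equation}\label{eq:diag}
\Pi(Z(s))=(s,\ldots,s)\,p(s),
\end{equation}
where $p(s)$ is a translation of $Y=(\mathbb Z/2)^3$.

We extend $Z$ to schemes. By Lemma \ref{le:switch}, we can write $x_y=x^{w_{y,1}}\cdots x^{w_{y,4}}$. Let $w_0$ be a positive power of the word $ab\,ad\,ac\,ab$ that is trivial in $\Gamma$, and put
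$$
Z(\ast)=w_0\prod_{y\in Y}\ \prod_{i=1}^4\langle w_{y,i}\rangle_\ast.
$$
This is a $K$-scheme with $32$ stars. For every $F\subseteq Y$ it has the value $\prod_{y\in F}x_y$.

The numbers of syllables $ab,ac,ad$ in $Z(ab)$, $Z(ac)$, $Z(ad)$ are the rows of the matrix
\begin{equation}\label{eq:matrix}
\begin{pmatrix}22&14&10\\27&15&13\\24&8&8\end{pmatrix},
\end{equation}
whose characteristic polynomial is again $X^3-45X^2-96X-256$. Give the syllables the weights of a positive eigenvector for $\mu$. Give $\ast$ the weight $A/(\mu-32)$, where $A$ is the total weight of the syllables in $Z(\ast)$; this is positive because $\mu>32$. The total weight $\|S\|$ of a scheme then satisfies
$$
\|Z(S)\|=\mu\|S\|.
$$
Rescale so that the smallest of the four weights is $1$, and let $\beta$ be the largest. Every value of $S$ has length at most $4\|S\|$.

The subgroup $K$ has finite index, so it is finitely generated and undistorted. It is therefore generated as a monoid by finitely many conjugates $x^{w_1},\ldots,x^{w_r}$. Taking a power of $\langle w_1\rangle_\ast\cdots\langle w_r\rangle_\ast$, we obtain for each $\ell\ge1$ a $K$-scheme $G(\ell)$ such that
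$$
\|G(\ell)\|\le C\ell
\quad\mbox{and}\quad
\{g\in K\mid |g|\le\ell\}\subseteq[G(\ell)].
$$
In particular $1\in[G(\ell)]$.

\begin{lemma}\label{le:blocks}
The following holds.
\begin{itemize}
\item[(a)] For each of the four symbols $s$, the scheme $Z(s)$ begins with $ab\,ad\,ac\,ab$.
\item[(b)] For $m\ge1$, the coset of $Z^m(s)$ is $aK$ if $s=ac$, and $K$ otherwise. In particular, $Z$ maps $K$-schemes to $K$-schemes.
\end{itemize}
\end{lemma}

\begin{proof}
For a syllable $s$, the word $\sigma\zeta\sigma(s)$ begins with $ac$, and $\zeta^2(ac)=(ab\,ad\,ac)^2$. Together with the choice of $w_0$, this gives (a).

Modulo $K$ we have $\zeta(ab)\equiv cac$. Hence
$$
\zeta^2(ab)\equiv cac\cdot acac\equiv a,\qquad \zeta^2(ac)\equiv(cac)^2=1,\qquad \zeta^2(ad)=x^2\equiv1.
$$
For $s=ab,ac,ad$ the word $\sigma\zeta\sigma(s)$ contains the syllable $ab$ exactly $2,1,0$ times. This gives (b) for $m=1$. If (b) holds for $m$, then the coset of $Z^m(Z(s))$ is $a^nK$, where $n$ is the number of syllables $ac$ in $Z(s)$. By \eqref{eq:matrix}, $n=14,15,8$ for the three syllables. For $s=\ast$ the number $n$ is even, since $Z(\ast)$ is a $K$-scheme.
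\end{proof}

\subsection{Lifting schemes}

\begin{proposition}\label{pr:lift}
Let $S$ be a $K$-scheme, let $j\ge0$, and let $g_y\in[S]$ for $y\in Y^j$. Then there is $g\in[Z^j(S)]$ such that $\Pi_j(g)=(g_y)_{y\in Y^j}$, with trivial permutation.
\end{proposition}

\begin{proof}
The case $j=0$ is trivial. Let $j=1$. Write $S=s_1\cdots s_n$ and $g_y=g_{y,1}\cdots g_{y,n}$ with $g_{y,i}\in[s_i]$. Put $p(\ast)=1$. By \eqref{eq:diag} and the definition of $Z(\ast)$, for every symbol $s$ and every family $(h_y)_{y\in Y}$ in $[s]$, some value of $Z(s)$ is mapped by $\Pi$ to $(h_y)\,p(s)$. For $s=s_i$ use the family that has $g_{y,i}$ at the position $y\,p(s_1)\cdots p(s_{i-1})$. The product of the resulting values is mapped to $(g_y)\,p(s_1)\cdots p(s_n)$. This permutation is trivial, because the $p(s)$ are commuting involutions or trivial, and each syllable occurs in $S$ an even number of times.

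To pass from $j$ to $j+1$, use the case $j=1$ to find, for each $y\in Y^j$, a value $h_y$ of $Z(S)$ with $\Pi(h_y)=(g_{(y,y')})_{y'\in Y}$. Then apply the induction hypothesis to the $K$-scheme $Z(S)$ and the family $(h_y)$.
\end{proof}

\begin{proposition}\label{pr:order}
There are elements $t_j\in acK$, $j\ge0$, with the following properties.
\begin{itemize}
\item[(a)] $|t_j|\le C\mu^j$, and $\Pi_j(t_j)$ is a cycle with label $ac$.
\item[(b)] If $S$ is a $K$-scheme and $h\in[S^{8^j}]$, then some $g\in[Z^j(S)]$ satisfies
$$
\ord(g\,t_j)\ge8^j\ord(h\cdot ac).
$$
\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $t_0=ac$ and let $t$ be given by Lemma \ref{le:t}. Fix $\ell\ge1$ with $t(ac)^{-1}\in[G(\ell)]$. By Proposition \ref{pr:lift}, there is $g\in[Z^j(G(\ell))]$ such that $\Pi_j(g\,t_j)$ is a cycle with label $t$. Put $t_{j+1}=g\,t_j$. Then $\Pi_{j+1}(t_{j+1})$ is a cycle with label $ac$. Moreover $g\in K$ and $|g|\le4\mu^j\|G(\ell)\|$, so the length bound follows by summing a geometric series.

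(b) Let $N=8^j$ and write $h=h_1\cdots h_N$ with $h_i\in[S]$. List $Y^j$ as $y_1,\ldots,y_N$ in the order of the cycle $\Pi_j(t_j)$, with the label at $y_N$. Choose $g\in[Z^j(S)]$ such that $\Pi_j(g)$ has trivial permutation and entry $h_i$ at $y_i$. The permutation of $\Pi_j(g\,t_j)$ is an $N$-cycle, and the $N$th power of this element has the entry $h\cdot ac$ at $y_1$. So its order is at least $N\ord(h\cdot ac)$.
\end{proof}

Suppose that $h$ is a value of a scheme $W$. If we could take $\|S\|\approx\|W\|/8^j$ in (b), then the order would be multiplied by $8^j$ and the weight by about $(\mu/8)^j=\rho^j$, as required. The next two subsections show that this is possible, with a small error, when $W$ is the image of a high power of $Z$.

\subsection{Aligning schemes}

For $K$-schemes $S,S'$ let $D(S,S')$ be the minimum of $\sum_i(\|S_i\|+\|S_i'\|)$ over all pairs of factorizations
$$
S=S_0P_1S_1\cdots P_rS_r,\qquad S'=S_0'P_1S_1'\cdots P_rS_r'\qquad(r\ge0)
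$$
into $K$-schemes, which may be empty. We call $(S_i,S_i')$ the \emph{unmatched pairs}. Clearly $D(S,S)=0$ and $D(S,S')\le\|S\|+\|S'\|$, and $D$ is subadditive under concatenation.

\begin{lemma}\label{le:common}
Let $V,S^{(1)},\ldots,S^{(R)}$ be $K$-schemes with $D(S^{(i)},V)\le\Delta$ for all $i$. Then there is a $K$-scheme $U$ with $\|U\|\le\|V\|+CR\Delta$ and $[S^{(i)}]\subseteq[U]$ for all $i$.
\end{lemma}

\begin{proof}
Fix optimal factorizations for each $i$. For every unmatched pair $(S',V')$ of $(S^{(i)},V)$ whose members are not both empty, insert $G(4\|S'\|+4\|V'\|)$ into $V$ directly after the factor $V'$. Let $U$ be the result of all these insertions. Its weight is as claimed.

To produce a given value of $S^{(i)}$, give the value $1$ to all insertions made for other indices, and copy the values of the matched factors. In an unmatched pair, let $g$ be the required value of $S'$ and let $h$ be any value of $V'$. Then $h^{-1}g$ lies in $K$ and has length at most $4\|S'\|+4\|V'\|$, so it is a value of the inserted scheme.
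\end{proof}

Let $m\ge1$. An \emph{$m$-block} is a scheme $Z^m(s)$, where $s$ is a symbol. Its weight lies between $\mu^m$ and $\beta\mu^m$. An \emph{$m$-scheme} is a $K$-scheme that is given as a product of $m$-blocks. For $1\le n\le m$ it is also an $n$-scheme, with the induced division into $n$-blocks. An \emph{$n$-cut} of it is a boundary between $n$-blocks, or one of its two ends, such that the prefix before this point is a $K$-scheme. The part between two $n$-cuts is an $n$-scheme. The \emph{position} of a point is the weight of the prefix before it. We have the following property for $1\le n<m$.
\begin{itemize}
\item[(B)] In an $m$-scheme, every $(n+1)$-block contains an occurrence of $Z^n(ab)$ that begins and ends at $n$-cuts.
\end{itemize}
Indeed, by Lemma \ref{le:blocks} the block begins with $Z^n(ab)Z^n(ad)Z^n(ac)Z^n(ab)$, and the prefix before the block has coset $K$ or $aK$. In the first case take the first of these four factors, and in the second case take the last. In particular, consecutive $n$-cuts are at distance at most $2\beta\mu^{n+1}$.

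\begin{lemma}\label{le:edit}
Any two $m$-schemes $S,S'$ satisfy
$$
D(S,S')\le Cm^{-1/2}\min(\|S\|,\|S'\|)+\big|\|S\|-\|S'\|\big|+6\beta\mu^m.
$$
\end{lemma}

\begin{proof}
Call $(\varepsilon,m)$ \emph{admissible} if the inequality holds for all $m$-schemes with $\varepsilon$ in place of $Cm^{-1/2}$. The pair $(2,1)$ is admissible, and increasing $m$ preserves admissibility. Put $c_1=1/(18\beta^2\mu^2)$. We prove the following claim: if $(\varepsilon,n)$ is admissible, $0<\varepsilon\le2$, and $\mu^{m-n}\ge24\beta\mu/\varepsilon$, then $(\varepsilon-c_1\varepsilon^2,m)$ is admissible.

Let $S,S'$ be $m$-schemes with $\|S\|\le\|S'\|$. Put
$$
P=Z^{m-1}(ab),\qquad \lambda=\|P\|,\qquad L=2\beta\mu^m,\qquad q=\lceil8\beta\mu/\varepsilon\rceil.
$$
Then $\mu^{m-1}\le\lambda\le L/(2\mu)$ and $q\le9\beta\mu/\varepsilon$. Also
\begin{equation}\label{eq:small}
L/q\le\varepsilon\lambda/4,\qquad 6\beta\mu^n\le\varepsilon\lambda/4.
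\end{equation}
In each $m$-block of $S$ and of $S'$ choose one occurrence of $P$ as in (B). At least $2\|S\|/L-3$ of the chosen occurrences in $S$ start at a position $\alpha\le\|S\|-L$. For each of them, the interval $[\alpha,\alpha+L]$ contains a whole $m$-block of $S'$. So we can select a \emph{partner}, namely a chosen occurrence in $S'$ starting at a position $\alpha'\in[\alpha,\alpha+L]$. By the pigeonhole principle, there are
$$
\nu\ge(2\|S\|/L-3)/q
$$
of these occurrences for which $\alpha'-\alpha$ lies in one interval of length $L/q$. Their starting positions are at least $\lambda$ apart, and $L/q\le\lambda/2$. Hence their partners are distinct, so disjoint, and they appear in the same order.

Match these $\nu$ occurrences with their partners. What remains is $\nu+1$ pairs of $(m-1)$-schemes, which are also $n$-schemes. The two weights differ by at most $L$ in the first pair, by at most $L/q$ in each inner pair, and by at most $\|S'\|-\|S\|+L$ in the last pair. (If $\nu=0$, there is just the pair $(S,S')$.) Apply the admissibility of $(\varepsilon,n)$ to each pair and use \eqref{eq:small}:
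\begin{align*}
D(S,S')&\le\varepsilon(\|S\|-\nu\lambda)+(\|S'\|-\|S\|)+2L+\nu L/q+(\nu+1)\,6\beta\mu^n\\
&\le\varepsilon\|S\|-\varepsilon\nu\lambda/2+(\|S'\|-\|S\|)+2L+\lambda/2.
\end{align*}
Here
$$
\frac{\varepsilon\nu\lambda}{2}\ge\frac{\varepsilon\lambda}{Lq}\|S\|-3\lambda\ge c_1\varepsilon^2\|S\|-3\lambda,
$$
and $2L+\frac72\lambda\le3L=6\beta\mu^m$. This proves the claim.

Now let $\varepsilon_0=2$ and $\varepsilon_{i+1}=\varepsilon_i-c_1\varepsilon_i^2$. Then $c_1\le1/\varepsilon_{i+1}-1/\varepsilon_i\le2c_1$, so $\varepsilon_i$ is within a constant factor of $1/(i+1)$. By the claim, passing from $\varepsilon_i$ to $\varepsilon_{i+1}$ requires increasing $m$ by at most $C(i+1)$. So $(\varepsilon_i,m)$ is admissible whenever $m\ge C(i+1)^2$, and the lemma follows.
\end{proof}

\subsection{Cutting a scheme into equal pieces}

\begin{proposition}\label{pr:cut}
There is a constant $M$ with the following property. For every $m\ge M$, every $m$-scheme $W$ and every integer $N\ge1$, there is a $K$-scheme $S$ such that $[W]\subseteq[S^N]$ and
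$$
\|S\|\le(1+Cm^{-1/4})\frac{\|W\|}{N}+CN\mu^m.
$$
\end{proposition}

\begin{proof}
Choose the integer $r\ge1$ with $m^{1/4}<\mu^r\le\mu m^{1/4}$. Put $m'=m-r$ and $m''=\lceil m/2\rceil$. Take $M$ so large that $m''\le m'$ and $2\beta\mu^{m''+1}\le\mu^m$ for all $m\ge M$.

We factor $W=S_1T_1\cdots S_\nu T_\nu T$ from left to right. Suppose that we have reached an $m'$-cut, which at the start is the left end. If the rest of $W$ weighs less than $\mu^m$, call it $T$ and stop. Otherwise let $S_i$ extend to the first $m''$-cut at distance at least $\mu^m$, and let $T_i$, which may be empty, extend from there to the next $m'$-cut. All factors are $K$-schemes, and the $S_i$ are $m''$-schemes. By (B),
$$
\mu^m\le\|S_i\|\le\mu^m+2\beta\mu^{m''+1}\le2\mu^m,\qquad \|T_i\|\le C\mu^{m'}.
$$
In particular $\nu\le\|W\|/\mu^m$. If $\nu=0$, take $S=G(4\mu^m)$. From now on assume that $\nu\ge1$.

Each $S_i$ lies within at most three consecutive $m$-blocks. It is determined by these blocks and by its starting point, which is the start of one of the at most $\beta\mu^r$ $m'$-blocks in the first of them. So the number $R$ of distinct schemes among the $S_i$ is at most $Cm^{1/4}$, however large $W$ is. By Lemma \ref{le:edit},
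$$
D(S_i,S_1)\le Cm^{-1/2}\mu^m+C\mu^{m''}\le Cm^{-1/2}\mu^m.
$$
By Lemma \ref{le:common}, there is a $K$-scheme $U'$ of weight at most $(1+Cm^{-1/4})\mu^m$ with $[S_i]\subseteq[U']$ for all $i$. Put $U=U'\,G(C\mu^{m'})$, with $C$ large enough. Since $\mu^{m'}\le m^{-1/4}\mu^m$, we get
$$
[S_iT_i]\subseteq[U]\ \mbox{ for all }i,\qquad \|U\|\le(1+Cm^{-1/4})\mu^m.
$$

Let $q=\lfloor\nu/N\rfloor$. The part of $W$ that follows $T_{qN}$ (all of $W$ if $q=0$) is a $K$-scheme of weight at most $CN\mu^m$. Put $S=U^q\,G(CN\mu^m)$, again with $C$ large enough. In $S^N$, the $qN$ copies of $U$ produce the values of the first $qN$ pairs $S_iT_i$. The last copy of $G$ produces the value of the remaining part, and the other copies of $G$ take the value $1$. So $[W]\subseteq[S^N]$, and the weight of $S$ is as claimed.
\end{proof}

\subsection{The construction}

Call a triple $(k,m,W)$ \emph{good} if $W$ is an $m$-scheme and the set $[W]\,t_m$ contains an element of order at least $8^k$.

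\begin{lemma}\label{le:step}
Let $(k,m,W)$ be good, with $m\ge M$, and let $j\ge1$. Then there is a good triple $(k+j,j,W')$ such that
\begin{equation}\label{eq:step}
\frac{\|W'\|}{\rho^{k+j}}\le(1+Cm^{-1/4})\frac{\|W\|}{\rho^k}+C\,\frac{64^j\mu^m}{\rho^k}.
\end{equation}
\end{lemma}

\begin{proof}
Let $w\in[W]$ satisfy $\ord(w\,t_m)\ge8^k$. Put $h=wz$, where $z=t_m(ac)^{-1}$. Then $z\in K$ and $|z|\le C\mu^m$. Let $S$ be given by Proposition \ref{pr:cut} for $N=8^j$, and put $S'=S\,G(C\mu^m)$. Using the last copy of $G$ for $z$, we see that $h\in[(S')^N]$. Since $h\cdot ac=w\,t_m$, Proposition \ref{pr:order}(b) shows that the triple $(k+j,j,W')$ with $W'=Z^j(S')$ is good. Finally, $\mu=8\rho$ gives
$$
\|W'\|=\mu^j\|S'\|\le(1+Cm^{-1/4})\rho^j\|W\|+C\,64^j\rho^j\mu^m.
\qedhere
$$
\end{proof}

\begin{theorem}\label{th:lower}
For every $k\ge1$ there is an element of $\Gamma$ of length at most $C\rho^k$ and order at least $8^k$.
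\end{theorem}

\begin{proof}
We may assume that $M$ is an integer and $M\ge5$. Put $k_0=m_0=5M$ and let $W_0$ be empty. The triple $(k_0,m_0,W_0)$ is good by Proposition \ref{pr:order}(a). Define
$$
m_{i+1}=\lfloor k_i/5\rfloor,\qquad k_{i+1}=k_i+m_{i+1}.
$$
All $m_i$ are at least $M$, so Lemma \ref{le:step} with $j=m_{i+1}$ gives good triples $(k_i,m_i,W_i)$ for all $i$.

The sequences $k_i$ and $m_i$ grow geometrically, so $\sum_i m_i^{-1/4}<\infty$. For $i\ge1$ we have $m_i\le k_i/5$. Hence, for $i\ge1$ and every $j\le k_i/5$,
$$
\frac{64^j\mu^{m_i}}{\rho^{k_i}}\le\left(\frac{64\mu}{\rho^5}\right)^{k_i/5}=\left(\frac{512}{\rho^4}\right)^{k_i/5}\le2^{-k_i/5}.
$$
So the multiplicative errors in \eqref{eq:step} have a finite product, and the additive errors have a finite sum. It follows that $\|W_i\|\le C\rho^{k_i}$ for all $i$.

Now let $k_i<k\le k_{i+1}$ with $i\ge1$. Apply Lemma \ref{le:step} to $(k_i,m_i,W_i)$ with $j=k-k_i\le k_i/5$. This gives a good triple $(k,j,W')$ with $\|W'\|\le C\rho^k$. The corresponding element has order at least $8^k$, and its length is at most
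$$
4\|W'\|+|t_j|\le C\rho^k+C\mu^{k/5}\le C\rho^k.
$$
For the finitely many $k\le k_1$, use $t_k$ and increase $C$.
\end{proof}

Given a large $n$, take the largest $k$ with $C\rho^k\le n$. Since $\rho^\theta=8$, Theorem \ref{th:lower} gives $\pi(n)\ge8^k\ge(n/(C\rho))^\theta$. Together with Theorem \ref{th:upper}, this proves our main result.

\begin{theorem}
There is $c_0>0$ such that the period growth function of the first Grigorchuk group satisfies
$$
c_0\,n^\theta\le\pi(n)\le165\,n^\theta\qquad\mbox{for all }n\ge1,
$$
where $\theta=\log8/\log\rho=1.1722\ldots$ and $\rho$ is the real root of $8X^3-45X^2-12X-4$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{Barr}
D.~A. Barrington.
\newblock Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$.
\newblock {\em J. Comput. System Sci.}, 38:150--164, 1989.

\bibitem{Bar98}
L.~Bartholdi.
\newblock The growth of Grigorchuk's torsion group.
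\newblock {\em Internat. Math. Res. Notices}, 20:1049--1054, 1998.

\bibitem{BE}
L.~Bartholdi and A.~Erschler.
\newblock Growth of permutational extensions.
\newblock {\em Invent. Math.}, 189:431--455, 2012.

\bibitem{BGS}
L.~Bartholdi, R.~I. Grigorchuk, and Z.~\v Suni\'c.
\newblock Branch groups.
\newblock In {\em Handbook of Algebra}, volume~3, pages 989--1112. North-Holland, 2003.

\bibitem{BS}
L.~Bartholdi and Z.~\v Suni\'c.
\newblock On the word and period growth of some groups of tree automorphisms.
\newblock {\em Comm. Algebra}, 29:4923--4964, 2001. arXiv:math/0005113.

\bibitem{BP}
A.~Best and Y.~Peres.
\newblock Edit distance in substitution systems.
\newblock arXiv:2501.00440.

\bibitem{BBIP}
A.~Bishop, C.~Bodart, L.~Issini, and D.~Perego.
\newblock Period growth and co-context-free groups.
\newblock arXiv:2601.13058.

\bibitem{Bra17}
H.~Bradford.
\newblock Uniform diameter bounds in branch groups.
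\newblock arXiv:1703.05852.

\bibitem{Bra21}
H.~Bradford.
\newblock Quantifying lawlessness in finitely generated groups.
\newblock arXiv:2112.08875.

\bibitem{EZ}
A.~Erschler and T.~Zheng.
\newblock Growth of periodic Grigorchuk groups.
\newblock {\em Invent. Math.}, 219:1069--1155, 2020.

\bibitem{Gri80}
R.~I. Grigorchuk.
\newblock Burnside's problem on periodic groups.
\newblock {\em Funct. Anal. Appl.}, 14:41--43, 1980.

\bibitem{Gri83}
R.~I. Grigorchuk.
\newblock On the Milnor problem of group growth.
\newblock {\em Dokl. Akad. Nauk SSSR}, 271:30--33, 1983.

\bibitem{Gri84}
R.~I. Grigorchuk.
\newblock Degrees of growth of finitely generated groups and the theory of invariant means.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 48(5):939--985, 1984.

\bibitem{Gri05}
R.~I. Grigorchuk.
\newblock Solved and unsolved problems around one group.
\newblock In {\em Infinite Groups: Geometric, Combinatorial and Dynamical Aspects}, volume 248 of {\em Progress in Mathematics}, pages 117--218. Birkh\"auser, 2005.

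\bibitem{Harpe}
P.~de~la Harpe.
\newblock {\em Topics in Geometric Group Theory}.
\newblock The University of Chicago Press, 2000.

\bibitem{Lys}
I.~Lysenok.
\newblock A system of defining relations for a Grigorchuk group.
\newblock {\em Mat. Zametki}, 38(4):503--516, 1985.

\bibitem{LMU}
I.~Lysenok, A.~G. Miasnikov, and A.~Ushakov.
\newblock The conjugacy problem in the Grigorchuk group is polynomial time decidable.
\newblock {\em Groups Geom. Dyn.}, 4(4):813--833, 2010.

\bibitem{MSU}
M.~Modi, M.~Seedhom, and A.~Ushakov.
\newblock Linear time algorithm for the conjugacy problem in the first Grigorchuk group.
\newblock arXiv:2011.04028.

\bibitem{Pet}
J.~M. Petschick.
\newblock Groups of small period growth.
\newblock arXiv:2201.04525.

\end{thebibliography}

\end{document}
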